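\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

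\begin{document}
\title[Vanishing Viscosity Limit with Arbitrary Viscosity Exponent]
{Vanishing Viscosity Limit and Uniform Fractional Regularity for
Compressible Fluid Flow with Arbitrary Viscosity Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite-energy solutions of the one-dimensional compressible Navier-Stokes equations with viscosity $\e\rho^\alpha$ converge, along a subsequence, to an entropy solution of the isentropic Euler equations, for every real $\alpha$ and every adiabatic exponent $\gamma>1$. The theorem of Chen and Perepelitsa treats $\alpha=0$, and its extension by Huang, Pan, Wang, Wang, and Zhai treats $2/3\le\alpha\le\gamma$. We also strengthen the conclusion, already for $\alpha=0$: the density and the momentum are bounded in a fractional Sobolev space uniformly in $\e$, and they converge in that space. No uniform pointwise bound is assumed, and the limit may contain vacuum. The full range of viscosities is reached through a pointwise bound on the viscosity along the flow and a truncated cubic velocity estimate. The regularity follows from a positive two-point entropy kernel when $\gamma\ge5/3$, and from an induction on scales based on Loewner's theorem when $\gamma<5/3$.
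\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the inviscid limit for a one-dimensional barotropic gas whose viscosity may depend on its density. On $\R^2_+=[0,\infty)\times\R$, the density $\rho$ and the velocity $u$ solve
\begin{equation}\label{NS}
\begin{cases}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+(\rho u^2+p)_x=(\mu^\e(\rho)u_x)_x,
\end{cases}
\end{equation}
with initial data $(\rho_0^\e,u_0^\e)$ that connect two constant states $(\rho^\pm,u^\pm)$, $\rho^\pm>0$. We write $m=\rho u$. The pressure and the internal energy are
\[
p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad e(\rho)=\frac{p(\rho)}{\gamma-1},\qquad \theta=\frac{\gamma-1}{2}>0.
\]
The viscosity $\mu^\e$ is a smooth positive function on $(0,\infty)$ such that
\begin{equation}\label{visc}
\mu^\e(1)=\e\in(0,1],\qquad |\rho\,(\mu^\e)'(\rho)|\le\Lambda\,\mu^\e(\rho),
\end{equation}
where $\Lambda\ge0$ is arbitrary but independent of $\e$. This includes $\mu^\e=\e\rho^\alpha$ for every $\alpha\in\R$. The formal limit as $\e\to0$ is the isentropic Euler system
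\begin{equation}\label{Euler}
\rho_t+m_x=0,\qquad m_t+(\rho u^2+p)_x=0.
\end{equation}

For artificial or numerical viscosity and bounded data, the limit was justified through compensated compactness by DiPerna \cite{DiPerna}, Ding-Chen-Luo \cite{DCL}, Lions-Perthame-Tadmor \cite{LPT}, and Lions-Perthame-Souganidis \cite{LPS}. LeFloch-Westdickenberg \cite{LW} carried the method over to finite energy. Chen-Perepelitsa \cite{CP} then proved that, for $\mu^\e=\e$, a subsequence of solutions of \eqref{NS} converges almost everywhere to a finite-energy entropy solution. Huang-Pan-Wang-Wang-Zhai \cite{HPWWZ} obtained this for $\mu^\e=\e\rho^\alpha$ with $2/3\le\alpha\le\gamma$. See also Germain-LeFloch \cite{GL} for capillary fluids, Schrecker-Schulz \cite{SS} for other pressure laws, and Chen-Kang-Vasseur \cite{CKV} for small $BV$ data. The interval $0<\alpha<2/3$, which lies between the results of \cite{CP} and \cite{HPWWZ}, contains the value $\alpha=1/3$ of a monatomic gas of hard spheres.

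Compensated compactness gives no modulus of continuity, and much less is known about regularity for large data. For $\gamma=3$, velocity averaging yields fractional regularity of entropy solutions of \eqref{Euler}; see \cite{LPT}, Jabin-Perthame \cite{JP}, and the recent work of Ancona-Marconi-Talamini \cite{AMT}. For $1<\gamma<3$, Golse \cite{Golse} found a logarithmic modulus for a class of bounded solutions away from the vacuum. Erceg-Karlsen-Mitrovi\'c \cite{EKM} obtained regularity of $\rho$ assuming regularity of $u$. For the multidimensional Navier-Stokes equations, Chen-Glimm \cite{CG} derived the inviscid limit from a Kolmogorov-type hypothesis, which amounts to fractional regularity uniformly in the viscosity.

In this paper we improve the theorem of \cite{CP} in two directions; the precise statement is Theorem \ref{main}. First, the limit holds for all $\gamma>1$ and all viscosities \eqref{visc}, and the $L^1$ condition imposed in \cite{CP} on the initial momentum is not needed. Second, uniform fractional regularity holds with no further hypothesis: there is $\beta=\beta(\gamma,\Lambda)>0$ such that
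\[
\sup_{0<\e\le1}\|(\rho^\e,m^\e)\|_{W^{\beta,1}((0,T)\times(-L,L))}<\infty\qquad\text{for all }T,L>0.
\]
The spatial $L^1$ modulus of continuity of the limit density is $O(\ell^s)$, where $s>0$ depends only on $\gamma$. For $\gamma\ge5/3$ we may take
\begin{equation}\label{s}
s=\frac{(\gamma-1)(5\gamma-3)}{2\gamma(7\gamma-5)}\quad\Big(\frac53\le\gamma\le3\Big),\qquad
s=\frac{2}{3\gamma-1}\quad(\gamma\ge3).
\end{equation}
For $\gamma\ge3$, this exponent is the best that bounds on the energy and the entropy dissipation can give (Remark \ref{sharp}). We do not determine the best exponent for $\gamma<3$, and for $\gamma<5/3$ our exponent is not explicit. As in \cite{CP}, the entropy inequality is obtained for the mechanical energy, not for all convex entropies.

The paper is arranged as follows. Section 2 collects the facts about weak entropies that we need. Section 3 contains the uniform estimates for \eqref{NS}. In Section 4 we prove the regularity estimate for $\gamma\ge5/3$. In Section 5 we reduce measure-valued solutions by Loewner's theorem and use this to control large increments. In Section 6 we control small increments and prove the regularity estimate for $\gamma<5/3$. In Section 7 we state and prove the main theorem.

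\section{Weak Entropy Pairs and an Interaction Identity}

Set $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$ and $r=\rho^\theta$, so that $\rho=r^{2\lambda+1}$. A state is a point $U=(u,r)$ of $\HH=\R\times(0,\infty)$, with Riemann invariants $w=u+r$ and $z=u-r$, or else the vacuum. We identify the vacuum with the point $*$ of the one-point compactification $\HH^*=\HH\cup\{*\}$. Functions on $\HH$ are extended by $0$ at $*$, and $|U-*|=\infty$ for $U\in\HH$.

Let $\varpi(\zeta)=c_\lambda[1-\zeta^2]_+^\lambda$ have integral one, and let $\chi(k)=c_\lambda[r^2-(k-u)^2]_+^\lambda$. The weak entropy pair generated by $\psi$ is (see \cite{LPT})
\begin{align*}
F^\psi=(\eta^\psi,q^\psi)&=\int\big(1,\theta k+(1-\theta)u\big)\chi(k)\psi(k)\,dk\\
&=\rho\int(1,u+\theta r\zeta)\,\psi(u+r\zeta)\,\varpi(\zeta)\,d\zeta.
\end{align*}
The choices $\psi=1$, $k$, and $k^2/2$ give the mass, the momentum, and the energy $\frac12\rho u^2+e$, together with their fluxes. If $\psi$ is convex, then $\eta^\psi$ is convex in $(\rho,m)$ \cite{LPT}. We write $y=(t,x)$, $\dv(\eta,q)=\eta_t+q_x$, and $(\eta,q)\wedge(\eta',q')=\eta q'-q\eta'$. Then
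\begin{equation}\label{wedge}
F^{\psi_1}\wedge F^{\psi_2}=\theta\iint(k_2-k_1)\chi(k_1)\chi(k_2)\psi_1(k_1)\psi_2(k_2)\,dk_1dk_2.
\end{equation}

Fix smooth monotone functions $(\bar\rho,\bar u)$ equal to $(\rho^\pm,u^\pm)$ for $\pm x\ge L_0$, and put
\[
E[\rho,u]=\int_\R\Big(\frac12\rho(u-\bar u)^2+e^*\Big)dx,\qquad e^*=e(\rho)-e(\bar\rho)-e'(\bar\rho)(\rho-\bar\rho).
\]
We use the notion of solution from \cite{CP}.

\begin{definition}\label{def}
A pair $(\rho,m)$ is a \emph{finite-energy entropy solution} of \eqref{Euler}, with data $(\rho_0,m_0)$ of energy at most $E_0$, if
\begin{enumerate}
\item[(i)] $E[\rho,u](t)\le C(E_0,t)$ for a.e. $t$, with $C$ continuous;
\item[(ii)] $\dv F^\psi\le0$ in distributions for $\psi\in\{\pm1,\pm k,k^2\}$;
\item[(iii)] the data are taken in the distributional sense.
\end{enumerate}
\end{definition}

For two states $U,U'$, write $[f]=f(U')-f(U)$ and
\[
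\varrho(U,U')=\min\Big\{1,\frac{|U-U'|}{\max\{r,r'\}}\Big\},\qquad d(U,U')=\max\{\rho,\rho'\}\,\varrho(U,U'),
\]
with $\varrho(*,*)=0$. Treating $\varrho\ge\frac12$ and $\varrho<\frac12$ separately, one finds
\begin{equation}\label{dist}
|[\rho]|\le Cd,\qquad |[m]|^2\le Cd\,\big(\rho(u^2+r^2)+\rho'(u'^2+r'^2)\big).
\end{equation}

Let $F_\xi=(\eta_\xi,q_\xi)$ be the pair generated by $e^{i\xi k}$. With the Bessel function $J=J_{\lambda+1/2}$, Poisson's integral gives, for $\xi>0$,
\begin{equation}\label{bessel}
\begin{gathered}
\eta_\xi=e^{i\xi u}A_r(\xi),\qquad A_r(\xi)=C_\lambda(r/\xi)^{\lambda+1/2}J(r\xi),\\
q_\xi=-i\theta\,\partial_\xi\eta_\xi+(1-\theta)u\eta_\xi.
\end{gathered}
\end{equation}
The decay of the Bessel functions yields
\begin{equation}\label{decay}
|\eta_\xi|\le C\rho(1+r|\xi|)^{-\lambda-1},\qquad |q_\xi|\le C(|u|+r)\rho(1+r|\xi|)^{-\lambda-1}.
\end{equation}
By \eqref{bessel}, the quantity $\cQ_\xi:=[\re F_\xi]\wedge[\im F_\xi]=\im(\overline{[\eta_\xi]}\,[q_\xi])$ equals
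\begin{equation}\label{Q}
\cQ_\xi(U,U')=-\frac\theta2\,\partial_\xi|[\eta_\xi]|^2-(1-\theta)[u]\,\im\big(\overline{\eta_\xi(U)}\,[\eta_\xi]\big).
\end{equation}

We estimate such quantities by a form of Varadhan's interaction identity. Its use for regularity is due to Golse \cite{Golse} and Golse-Perthame \cite{GP}. For $h\in\R^2$, let $D_hf=f(\cdot+h)-f$ and $\la f\ra_h=\int_0^1f(\cdot+\zeta h)\,d\zeta$.

\begin{lemma}\label{inter}
Let $G_1,G_2$ be vector fields with $G_i,\dv G_i\in L^2_{loc}$, and let $Z=h\wedge\la G_1\ra_h$. Then
\[
D_hG_1\wedge D_hG_2=-\dv(ZD_hG_2)+Z\,D_h\dv G_2+\la\dv G_1\ra_h\;h\wedge D_hG_2.
\]
\end{lemma}

\begin{proof}
Since $D_hG_1=\la h\cdot\nabla G_1\ra_h$, differentiation gives $\nabla Z\cdot G=-D_hG_1\wedge G+\la\dv G_1\ra_h\,h\wedge G$ for every vector $G$. Take $G=D_hG_2$.
\end{proof}

\section{Uniform Estimates for General Viscosity Coefficients}

By a \emph{smooth solution} we mean a classical solution of \eqref{NS} such that, for each $T$, the functions $\rho,1/\rho,u$ are bounded on $[0,T]\times\R$, the functions $\rho-\bar\rho,u-\bar u,\rho_x$ belong to $L^\infty(0,T;L^2)$, and $u_x\in L^2((0,T)\times\R)$. These bounds may depend on $\e$, and serve only to discard the fluxes at $x=\pm\infty$. Existence is discussed in Remark \ref{exist}.

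In this section we drop the index $\e$, write $S=\mu(\rho)u_x$, and assume
\begin{equation}\label{data}
E[\rho_0,u_0]\le E_0,\qquad \int_\R\frac{\mu(\rho_0)^2|\rho_{0,x}|^2}{\rho_0^3}\,dx\le E_1.
\end{equation}
Constants depend only on $\gamma,\Lambda,\bar\rho,\bar u,E_0,E_1,T$, and $L$.

\subsection{Estimate I: Energy and Size of the Viscosity}

We estimate the energy together with the energy of the effective velocity of Kanel \cite{Kanel} and Bresch-Desjardins \cite{BD}. Their sum controls $\mu(\rho)$ pointwise.

\begin{lemma}\label{energy}
There is $\kappa_0=\kappa_0(\gamma,\Lambda)\in(0,\frac12]$ such that
\[
\sup_{t\le T}E[\rho,u]+\int_0^T\!\!\int_\R\mu(u_x^2+r_x^2)\,dxdt\le C,\qquad \sup_{[0,T]\times\R}\mu(\rho)\le C\e^{2\kappa_0}.
\]
In particular, $\|S\|_{L^2((0,T)\times\R)}\le C\e^{\kappa_0}$. Moreover, $E[\rho,u](t)\le(1+E_0+C\e^{2\kappa_0})e^{C_1t}$ for $t\le T$, with $C_1=C_1(\gamma,\bar\rho,\bar u)$.
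\end{lemma}

\begin{proof}
The function $v=u+\mu\rho_x/\rho^2$ satisfies $\rho(v_t+uv_x)+p_x=0$ and $(v-u)p_x=\mu r_x^2$. Hence
\begin{equation}\label{two}
\begin{aligned}
\frac{d}{dt}E[\rho,u]+\int\mu u_x^2\,dx&=\mathcal R(u)+\int S\bar u_x\,dx,\\
\frac{d}{dt}E[\rho,v]+\int\mu r_x^2\,dx&=\mathcal R(v),
\end{aligned}
\end{equation}
where
\[
\mathcal R(V)=u^+p(\rho^+)-u^-p(\rho^-)-\int_{-L_0}^{L_0}\Big(\bar u_x\big(p+m(V-\bar u)\big)+m\,e'(\bar\rho)_x\Big)dx.
\]
Thus $\mathsf E=E[\rho,u]+E[\rho,v]$ satisfies $\mathsf E(0)\le C$ and
\begin{equation}\label{gron}
\frac{d\mathsf E}{dt}+\frac12\int\mu(u_x^2+r_x^2)\,dx\le C\big(1+\mathsf E+\sup_x\mu(\rho)\big).
\end{equation}

Choose $R_0$ with $2/R_0\le\bar\rho\le R_0/2$, and let $c_0=\min\{\frac12,\theta\}$. For $R\ge R_0$, the open set $O=\{x:\rho\notin[1/R,R]\}$ has finite measure, and $\rho\le CR^{-2c_0}e^*$ on it. By \eqref{visc}, $\mu(\rho)\le\e R^\Lambda$ off $O$, while $|\mu(\rho)_x|\le\Lambda\rho|v-u|$ everywhere. Integrating from an endpoint of each component of $O$ gives
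\begin{equation}\label{mu}
\sup_x\mu(\rho)\le\e R^\Lambda+\Lambda\Big(\int_O\rho\,dx\Big)^{1/2}\Big(\int\rho(v-u)^2dx\Big)^{1/2}\le\e R^\Lambda+CR^{-c_0}\mathsf E.
\end{equation}
Take $R=R_0$ and apply Gronwall's inequality to \eqref{gron}. This bounds $\mathsf E$ and the dissipation. Then take $R=R_0\e^{-1/(\Lambda+c_0)}$ in \eqref{mu}. This bounds $\mu(\rho)$ with $2\kappa_0=c_0/(\Lambda+c_0)$. The last assertion now follows from the first identity in \eqref{two}.
\end{proof}

\subsection{Estimate II: Entropy Dissipation}

\begin{lemma}\label{diss}
If $\psi',\psi''\in L^\infty(\R)$, then $\dv F^\psi=\mathfrak m^\psi+\partial_xg^\psi$, where
\[
\|\mathfrak m^\psi\|_{L^1((0,T)\times\R)}\le C\|\psi''\|_\infty,\qquad \|g^\psi\|_{L^2((0,T)\times\R)}\le C\e^{\kappa_0}\|\psi'\|_\infty.
\]
\end{lemma}

\begin{proof}
We have $\dv F^\psi=\eta^\psi_mS_x$ and $\eta^\psi_m=\int\psi'(u+r\zeta)\varpi\,d\zeta$. So we may take
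\begin{equation}\label{mpsi}
g^\psi=\eta^\psi_mS,\qquad \mathfrak m^\psi=-\mu u_x\int\psi''(u+r\zeta)(u_x+\zeta r_x)\varpi\,d\zeta,
\end{equation}
and apply Lemma \ref{energy}.
\end{proof}

\subsection{Estimate III: Truncated Higher Integrability}

The cubic velocity estimate of \cite{LPT,CP} uses $\psi'(k)=|k|$. It produces the term $\mu|u||u_x|$, which is hard to control near the vacuum when $0<\alpha<2/3$. We avoid this term by truncating $\psi'$ at a height that tends to infinity as $\e\to0$.

\begin{lemma}\label{higher}
With $M=\e^{-\kappa_0}$,
\[
\int_0^T\!\!\int_{-L}^L\Big(\rho^{\gamma+1}+\rho u^2\min\{|u|,M\}+\rho r^2\min\{r,M\}\Big)dxdt\le C.
\]
\end{lemma}

\begin{proof}
The first term is treated as in \cite{CP}. Let $\varphi(x)$ be a cutoff equal to $1$ on $[-L,L]$, and let $Y=\int_{-\infty}^x\varphi\rho$. Then $Y$ and $Y_t+\varphi m=\int_{-\infty}^x\varphi'm$ are bounded by Lemma \ref{energy}. When the momentum equation is tested with $\varphi Y$, the terms $\varphi^2m^2$ cancel, and we get $\iint\varphi^2\rho(p-S)\le C$. Since $\rho|S|\le\frac12\rho p+C(1+S^2)$, the bound on $\rho^{\gamma+1}$ follows.

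Next let $\psi$ be odd with $\psi'(k)=\min\{|k|,M\}$. Over any interval of length $l$, $\psi$ increases by at least $\frac l2\min\{\frac l4,M\}$. Therefore
\begin{align*}
q^\psi&=\rho\int_0^1\Big(u\big(\psi(r\zeta+u)-\psi(r\zeta-u)\big)+\theta r\zeta\big(\psi(u+r\zeta)-\psi(u-r\zeta)\big)\Big)\varpi\,d\zeta\\
&\ge c\rho\big(u^2\min\{|u|,M\}+r^2\min\{r,M\}\big).
\end{align*}
Let $\tilde\eta$ be $\eta^\psi$ minus its first-order Taylor polynomial in $(\rho,m)$ at the left end state. Let $\tilde q$ be the corresponding flux, normalized to vanish at that state. The Taylor coefficients are bounded independently of $M$, so $|\tilde q-q^\psi|\le C(1+\rho u^2+p)$. Since $k^2/2\pm\psi$ are convex, $|\tilde\eta|$ is at most the energy density relative to $(\rho^-,u^-)$. Finally,
\[
\tilde\eta_t+\tilde q_x=\mathfrak m^\psi+(\tilde\eta_mS)_x,\qquad |\tilde\eta_m|\le2M.
\]
Test this with a nonincreasing function $\varphi(x)$ that equals $1$ near $-\infty$, vanishes near $+\infty$, and has $\varphi'<0$ on $[-L,L]$. We obtain $\iint|\varphi'|q^\psi\le C+CM\|S\|_{L^2}\le C$.
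\end{proof}

Sections 4--6 use only the following consequences of these estimates. Let $\Omega=(0,T)\times(-L-3,L+3)$.

\begin{definition}\label{approx}
Let $0\le\delta\le1$. A measurable map $U:\Omega\to\HH^*$ is a \emph{$\delta$-approximate solution}, with constant $C_0$, if
\[
\operatorname*{ess\,sup}_t\int\rho(1+u^2+r^2)\,dx+\int_\Omega\rho^{\gamma+1}\,dy\le C_0
\]
and if, whenever $\psi',\psi''\in L^\infty$, one has $\dv F^\psi(U)=\mathfrak m^\psi+\partial_xg^\psi$ in $\Omega$ with
\[
|\mathfrak m^\psi|(\Omega)\le C_0\|\psi''\|_\infty,\qquad \|g^\psi\|_{L^2(\Omega)}\le C_0\delta\|\psi'\|_\infty.
\]
\end{definition}

Thus the solutions of \eqref{NS} are $\e^{\kappa_0}$-approximate solutions, with $C_0$ independent of $\e$. Our aim is to bound
\[
\cS(U;\ell)=\int_0^T\!\!\int_{-L}^Ld\big(U(t,x),U(t,x+\ell)\big)\,dxdt.
\]

\section{Regularity Estimate for $\gamma\in[5/3,\infty)$}

In this range $\lambda\le1$, and a suitable superposition of the forms $\cQ_\xi$ is positive. Put $\iota=\min\{1,1/\theta\}$.

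\begin{lemma}\label{positive}
Let $\gamma\ge5/3$ and $0<\tau\le1$. For all states $U,U'$,
\[
\int_0^\infty\xi^{2\lambda+1}e^{-\tau^2\xi^2/2}\cQ_\xi(U,U')\,d\xi\ge c\,d(U,U')-C\tau^\iota(1+\rho+\rho').
\]
\end{lemma}

\begin{proof}
By symmetry and continuity we may assume $0<r'\le r$.

\emph{Step 1.} For $a>0$, let $Y=\frac{a^2-(r-r')^2}{4rr'}$. We use two classical integrals \cite[\S\S13.42, 13.46]{Watson}:
\[
\int_0^\infty J(r\xi)J(r'\xi)\frac{d\xi}{\xi}=\theta\Big(\frac{r'}{r}\Big)^{\lambda+1/2},
\]
\begin{equation}\label{mac}
2\sqrt{rr'}\int_0^\infty J(r\xi)J(r'\xi)\sin(a\xi)\,d\xi=
\begin{cases}
0,&Y<0,\\
\mathsf P_\lambda(1-2Y),&0<Y<1,\\
-\frac2\pi\sin(\pi\lambda)\,\mathsf Q_\lambda(2Y-1),&Y>1.
\end{cases}
\end{equation}
Here the Legendre function $\mathsf Q_\lambda$ is positive on $(1,\infty)$, and
\[
\mathsf P_\lambda(1-2Y)=1-\sum_{j\ge1}c_jY^j,\qquad c_1=\lambda(1+\lambda),\quad c_{j+1}=\frac{(j-\lambda)(j+1+\lambda)}{(j+1)^2}\,c_j.
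\]
By the first integral, there is $c_*=c_*(\gamma)>0$ with $c_*\int_0^\infty\xi^{2\lambda}A_rA_{r'}\,d\xi=\rho'$. Define
\[
X(a)=c_*\int_0^\infty\xi^{2\lambda}A_rA_{r'}(1-\cos a\xi)\,d\xi.
\]
Then $X(0)=0$ and $X(\infty)=\rho'$. By \eqref{decay}, $X'\in L^2(\R)$, and for $a>0$ it equals $(rr')^\lambda/(2\theta)$ times the right side of \eqref{mac}.

\emph{Step 2.} We claim that the even function
\[
\Phi(a)=\tfrac12(\rho-\rho')+X(a)-(1-\theta)aX'(a)
\]
satisfies, for a.e. $a>0$,
\begin{equation}\label{Phi}
\Phi(a)\ge c(\rho-\rho')+c(rr')^\lambda\big(\min\{a,r+r'\}-(r-r')\big)_+.
\end{equation}
If $\lambda\le0$, then $\theta\ge1$, $X'\ge0$, and $c_j\le0$, so the claim is immediate.

Let $0<\lambda\le1$. For $Y<0$ we have $\Phi=\frac12(\rho-\rho')$. For $Y>1$ we have $X'\le0$, hence $X\ge\rho'$ and $\Phi\ge\frac12\rho$. It remains to treat $0<Y<1$. Since $\sigma^{2\lambda}+(r+r'-\sigma)^{2\lambda}\ge2(rr')^\lambda$ for $r'\le\sigma\le r$, integration gives $\rho-\rho'\ge(2\lambda+1)(r-r')(rr')^\lambda$. So, at the left end of this range,
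\[
\Phi\big((r-r')+\big)=\tfrac12(\rho-\rho')-\lambda(r-r')(rr')^\lambda\ge\tfrac\theta2(\rho-\rho').
\]
Furthermore, $0\le c_j\le2\lambda$ and $a\,\partial_aY\ge2Y$. Hence
\[
\Phi'=\theta X'-(1-\theta)aX''\ge\frac{(rr')^\lambda}{2}\Big(1+\sum_{j\ge1}(4\lambda j-1)c_jY^j\Big)\ge\frac{(rr')^\lambda}{4},
\]
because only the terms with $j<1/(4\lambda)$ are negative. This proves \eqref{Phi}. Separating the cases $r'\le r/2$ and $r'>r/2$, we deduce
\[
\Phi(a)\ge c\rho\min\Big\{1,\frac{|a|+r-r'}{r}\Big\}.
\]

\emph{Step 3.} Let $\mathsf g$ be the centered Gaussian density of variance $\tau^2$, and let $a=u'-u$. By Step 2,
\[
(\Phi*\mathsf g)(a)\ge c\,d(U,U')-C\rho\min\{1,\tau/r\}.
\]
Insert \eqref{Q} into the integral in the lemma and integrate by parts. Since $\theta(2\lambda+1)=1$, the product of $c_*$ and that integral equals
\[
c_*\int_0^\infty\xi^{2\lambda}(1-\theta\tau^2\xi^2)e^{-\tau^2\xi^2/2}\Big(\frac{A_r^2+A_{r'}^2}{2}-A_rA_{r'}\cos a\xi\Big)d\xi-(1-\theta)a\,(X'*\mathsf g)(a).
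\]
Now $(aX')*\mathsf g=a(X'*\mathsf g)+\tau^2(X'*\mathsf g)'$. Hence this expression differs from $(\Phi*\mathsf g)(a)$ by at most
\[
C\int_0^\infty\xi^{2\lambda}\min\{1,\tau^2\xi^2\}(A_r^2+A_{r'}^2)\,d\xi\le C\rho\min\{1,\tau/r\}+C\rho'\min\{1,\tau/r'\},
\]
by \eqref{decay}. Finally, $\rho\min\{1,\tau/r\}\le\tau^\iota\rho^{1-\theta\iota}\le\tau^\iota(1+\rho)$.
\end{proof}

\begin{proposition}\label{reg1}
Let $\gamma\ge5/3$, and let $s$ be given by \eqref{s}. Every $\delta$-approximate solution satisfies $\cS(U;\ell)\le C\ell^s$ for $\delta\le\ell\le1$, with $C=C(\gamma,C_0,T,L)$.
\end{proposition}

\begin{proof}
Let $\lambda_+=\max\{\lambda,0\}$ and $\ell_1=\ell^{1-\theta\lambda_+/\gamma}$. By \eqref{decay},
\[
\xi^{2\lambda+1}|F_\xi|^2\le C\rho(1+u^2+r^2),\qquad \xi^{2\lambda+1}|\eta_\xi|\le C(r\xi)^{\lambda_+}.
\]
The energy bound and H\"older's inequality then give, uniformly in $t$ and $x$,
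\[
\xi^{2\lambda+1}\|F_\xi\|_{L^2_x}^2\le C,\qquad \xi^{2\lambda+1}\|\eta_\xi\|_{L^2_x}\le C\xi^{\lambda_+},\qquad \xi^{2\lambda+1}\int_x^{x+\ell}|\eta_\xi|\le C\ell_1\xi^{\lambda_+}.
\]
The field $F_\xi-(0,g^\psi)$, $\psi=e^{i\xi k}$, has a divergence of mass at most $C\xi^2$, and $\|g^\psi\|_{L^2}\le C\delta\xi$. Mollify this field and apply Lemma \ref{inter} to its real and imaginary parts, with $h=(0,\ell)$. Test with $\Gamma=\Gamma_1(t)\Gamma_2(x)$, where $\Gamma_2$ is a cutoff between $[-L,L]$ and $[-L-1,L+1]$, and $\Gamma_1\in C_c^\infty(0,T)$ satisfies $0\le\Gamma_1\le1$ and $\int|\Gamma_1'|\le2$.

For this $h$, both $Z$ and $h\wedge D_hG_2$ involve only $\eta_\xi$. Removing the mollification, we find
\[
\xi^{2\lambda+1}\Big|\int\Gamma\,\cQ_\xi\big(U,U(\cdot+h)\big)\,dy\Big|\le C\big(\ell+\delta\xi^{1+\lambda_+}+\ell_1\xi^{2+\lambda_+}\big).
\]
The three terms come from $\nabla\Gamma$, from $g^\psi$, and from the divergences, respectively. Now integrate in $\xi$, use Lemma \ref{positive}, and let $\Gamma_1\uparrow1$. The result is
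\[
\cS(U;\ell)\le C\big(\tau^\iota+\ell_1\tau^{-3-\lambda_+}\big).
\]
The choice $\tau^{\iota+3+\lambda_+}=\ell_1$ gives \eqref{s}.
\end{proof}

\begin{remark}\label{sharp}
For $\gamma\ge3$, the exponent in Proposition \ref{reg1} cannot be increased. The example is in the spirit of De Lellis-Westdickenberg \cite{DW}. Take two states $U_1,U_2$ joined by a stationary shock, and let $U$ alternate between $\tau U_1$ and $\tau U_2$ on vertical strips of width $\ell=\tau^{3+1/\theta}$. Affine functions $\psi$ produce no dissipation, so $|[q^\psi]|\le C\ell\|\psi''\|_\infty$ at each interface. Thus $U$ is a $0$-approximate solution with $C_0$ independent of $\tau\le1$, while $\cS(U;\ell)\ge c\tau^{1/\theta}=c\ell^{2/(3\gamma-1)}$. Half of the jumps are inadmissible, so this does not show optimality for limits of \eqref{NS}.
\end{remark}

\section{Reduction of Measure-Valued Solutions and Large Increments}

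In Sections 5--6 we assume $1<\gamma<5/3$, that is, $\lambda>1$. Set $n=1+\theta/2$ and
\[
\omega(U)=r^{4\lambda+7/4}(1+|U|)^{-3/2},\qquad d_\omega(U,U')=\big(\omega(U)+\omega(U')\big)\varrho(U,U')^n.
\]
Note that $\omega(U)$ and $\omega(U')$ are comparable when $\varrho(U,U')\le\frac12$. If $\psi,\psi_1,\psi_2$ are supported in $[-R,R]$, $R\ge1$, then their entropy pairs vanish outside $\Sigma_R=\{U\in\HH:|u|\le r+R\}$. On $\Sigma_R$,
\begin{equation}\label{growth}
\begin{gathered}
|F^\psi|\le CR\|\psi\|_\infty\,\rho,\qquad |F^{\psi_1}\wedge F^{\psi_2}|\le C_{\psi_1,\psi_2}\,r^{4\lambda},\\
\omega\ge c_R\min\{r^{4\lambda+7/4},r^{4\lambda+1/4}\}.
\end{gathered}
\end{equation}
After multiplication by a cutoff that vanishes for large $r$, the pair $F^\psi$ is continuous on $\HH^*$.

Fix a countable family $\cF\subset C_c^\infty(\R)$ with two properties. Every open interval supports a nonnegative member with integral one. On every bounded interval, some member equals $1$ and some member equals $k$.

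The reduction theorems in \cite{DiPerna,DCL,LPS,LW,CP} require bounded support or moments that will not be available. We therefore give a different proof. It rests on Loewner's theorem \cite{Loewner}: if $f\in C^1(\cI)$ on an open interval $\cI$, and the kernel $(f(k_2)-f(k_1))/(k_2-k_1)$ is positive semidefinite, then $f$ is real analytic on $\cI$.

\begin{lemma}\label{reduction}
Let $\nu$ be a probability measure on $\HH^*$ with $\la\nu,\omega\ra<\infty$ and
\begin{equation}\label{tartar}
\la\nu,F^{\psi_1}\wedge F^{\psi_2}\ra=\la\nu,F^{\psi_1}\ra\wedge\la\nu,F^{\psi_2}\ra\qquad\text{for all }\psi_1,\psi_2\in\cF.
\end{equation}
Then $\nu$ is a Dirac mass.
\end{lemma}

\begin{proof}
Denote $\nu$-averages by bars. By dominated convergence, $k\mapsto\chi(k)$ is continuous with values in $L^2(\nu)$, and $\overline{u\chi(k)}$ is continuous. If $\overline{\chi(k)}\equiv0$, then $\nu=\delta_*$. Otherwise, let $\cI$ be a component of $\{k:\overline{\chi(k)}>0\}$, and define on $\cI$
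\[
\phi_k=\frac{\chi(k)}{\overline{\chi(k)}},\qquad f(k)=\theta k+(1-\theta)\overline{u\phi_k}.
\]
Let $\psi_i$ concentrate at $k_i\in\cI$ in \eqref{tartar}. By \eqref{wedge},
\[
\frac{f(k_2)-f(k_1)}{k_2-k_1}=\theta\,\overline{\phi_{k_1}\phi_{k_2}}.
\]
The right side is a continuous Gram kernel. Hence $f\in C^1$, and by Loewner's theorem this kernel is analytic on $\cI\times\cI$.

Take its $j$th difference quotient in both variables. This shows that the $j$th difference quotients of $k\mapsto\phi_k$ have $L^2(\nu)$-norm at most $C^{j+1}j!$ on compact subintervals. Therefore $k\mapsto\overline{g\phi_k}$ is analytic on $\cI$ for every $g\in L^2(\nu)$.

For $k_0\in\cI$ and $g=\mathbf 1_{\{w<k_0\}}$, this function vanishes for $k>k_0$, and hence on all of $\cI$. The same reasoning applies to $g=\mathbf 1_{\{z>k_0\}}$. So, for $\nu$-a.e. state, $(z,w)$ either misses $\cI$ or contains it. In the second case $(z,w)=\cI$, because $\overline{\chi(k)}>0$ on $(z,w)$ for each state in $\supp\nu$. Thus the states that meet $\cI$ form a single atom, of mass $a>0$. For $k_1\ne k_2$ in $\cI$, the commutation relation now reads $a=a^2$.
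\end{proof}

We also need a linearized version.

\begin{lemma}\label{linear}
Let $V\in\HH^*$, and let $\sigma\ge0$ be a Radon measure on $\HH^*\setminus\{V\}$. Suppose that, for all $\psi_1,\psi_2\in\cF$, the function
\[
\big(F^{\psi_1}-F^{\psi_1}(V)\big)\wedge\big(F^{\psi_2}-F^{\psi_2}(V)\big)
\]
is $\sigma$-integrable with integral zero. Then $\sigma=0$.
\end{lemma}

\begin{proof}
Take $\psi_1,\psi_2\ge0$ with $\supp\psi_1$ to the left of $\supp\psi_2$, so that \eqref{wedge} is nonnegative. If $V=*$, these choices already give $\sigma=0$.

If $V\in\HH$, use those supported outside $[z_V,w_V]$. They show that $\sigma$ is carried by $*$ and by the states with $|u-u_V|\le r_V-r$. Now take $\psi_1=1$ and $\psi_2=k$ on $[z_V,w_V]$. On the remaining states, the integrand is $[\rho][p]-\rho\rho_V[u]^2$. This is positive at $*$. It is positive at the other states too, since the Cauchy-Schwarz inequality gives
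\[
[u]^2\le[r]^2=\Big(\int_\rho^{\rho_V}\frac{\sqrt{p'(\zeta)}}{\zeta}\,d\zeta\Big)^2<\frac{[\rho][p]}{\rho\rho_V}.\qedhere
\]
\end{proof}

Let $Q=(-1,1)^2$. For $U:Q\to\HH^*$ with $\rho\in L^2(Q)$, let $e^\psi(U)$ be the distance in $L^2(Q)$ from $F^\psi(U)$ to the divergence-free fields.

\begin{proposition}\label{large}
Let $B\subset\HH$ be compact, and let $\delta_0,\kappa>0$. There are $\ell_0\in(0,\frac14)$, $C>0$, and a finite set $\cF_0\subset\cF$ such that, for all such $U$ and all $|h|\le\ell_0$,
\begin{multline*}
\big|\{y\in\tfrac12Q:\ U(y)\in B,\ |D_hU(y)|>\delta_0\}\big|\\
\le\kappa\int_Q\!\int_Qd_\omega\big(U(y),U(y')\big)\,dydy'+C\|\rho\|_{L^2(Q)}\sum_{\psi\in\cF_0}e^\psi(U).
\end{multline*}
\end{proposition}

\begin{proof}
\emph{Step 1.} Suppose not. Then there are $U_j$ and $h_j\to0$ for which the left side is a number $a_j\in(0,1]$, the double integral is at most $a_j/\kappa$, and $\|\rho_j\|_2\,e^\psi(U_j)=o(a_j)$ for each $\psi\in\cF$. Since $e^\psi(U_j)\le C\|\rho_j\|_2$, there are fields $E_j^\psi$ with
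\begin{equation}\label{Ej}
\dv\big(F^\psi(U_j)-E_j^\psi\big)=0,\qquad \|E_j^\psi\|_2\big(\|E_j^\psi\|_2+\|\rho_j\|_2\big)=o(a_j).
\end{equation}
By Chebyshev's inequality, $U_j$ has a value $V_j$ such that
\begin{equation}\label{Vj}
\int_Qd_\omega(U_j,V_j)\,dy\le a_j/\kappa,\qquad \rho(V_j)\le\|\rho_j\|_2.
\end{equation}
As $U_j\in B$ on a set of measure at least $a_j$, the numbers $\omega(V_j)$ are bounded. Passing to a subsequence, $V_j\to V$ in $\HH^*$. By \eqref{growth}, $F^\psi(V_j)\to F^\psi(V)$.

Put $G_j^\psi=F^\psi-F^\psi(V_j)$, $\vartheta=\frac{2\lambda+1}{4\lambda+7/4}$, and $\vartheta'=\frac{2\lambda+1}{4\lambda+1/4}$. Then $\frac12<\vartheta<\vartheta'<\frac34$. We claim that
\begin{equation}\label{G}
|G_j^\psi(U)|\le C\big(d_\omega(U,V_j)^\vartheta+d_\omega(U,V_j)^{\vartheta'}\big).
\end{equation}
If $\varrho(U,V_j)>\frac12$, this follows from \eqref{growth}. If $\varrho(U,V_j)\le\frac12$ and $G_j^\psi(U)\ne0$, then one of the two states lies in $\Sigma_R$ and has bounded $\omega$. So both states are bounded, with comparable densities, and $|G_j^\psi(U)|\le C\rho\varrho\le C\omega^\vartheta\varrho^{n\vartheta}$, since $n\vartheta\le1$.

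\emph{Step 2. The case $a_j\to0$.} Fix $\psi_1,\psi_2\in\cF$, supported in $[-R,R]$. Let $0\le\varphi\in C_c^\infty(Q)$ equal $1$ on $\frac34Q$. The fields $H_i=G_j^{\psi_i}(U_j)-E_j^{\psi_i}$ are divergence-free, and $\|H_i\|_{4/3}=o(a_j^{1/2})$ by \eqref{Ej}--\eqref{G}. Using a stream function of $H_1$ and the embedding $W^{1,4/3}\subset L^4$, we get
\[
\Big|\int\varphi\,H_1\wedge H_2\,dy\Big|\le C\|H_1\|_{4/3}\|H_2\|_{4/3}=o(a_j).
\]
Let $\sigma_j$ be the image of $a_j^{-1}\varphi\,dy$ under $U_j$. By \eqref{Ej} and \eqref{Vj},
\begin{equation}\label{sigma}
\int G_j^{\psi_1}\wedge G_j^{\psi_2}\,d\sigma_j\to0,\qquad \int d_\omega(\cdot,V_j)\,d\sigma_j\le C.
\end{equation}
A subsequence of $\sigma_j$ converges vaguely on $\HH^*\setminus\{V\}$ to a measure $\sigma$. This measure is not zero. Indeed, $\sigma_j$ gives mass at least $\frac12$ to a fixed compact subset of $\HH^*\setminus\{V\}$: the set $B$ if $V=*$, and the set $\{|U-V|\ge\frac12\min\{\delta_0,r_V\}\}$ otherwise.

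Two regions contribute little to the first integral in \eqref{sigma}, uniformly in $j$. On $\Sigma_R\cap\{r>R_1\}$ with $R_1$ large, \eqref{growth} bounds the integrand by $Cr^{4\lambda}\le CR_1^{-1/4}d_\omega(\cdot,V_j)$. Where $|G_j^{\psi_1}|+|G_j^{\psi_2}|\le\tau\le1$, estimate \eqref{G} bounds it by $C\tau^{2-1/\vartheta}d_\omega(\cdot,V_j)$. By lower semicontinuity, the corresponding contributions for $\sigma$ are small as well. After these regions are cut off, the integrands converge uniformly to a continuous function with compact support in $\HH^*\setminus\{V\}$. Hence $\sigma$ satisfies the hypothesis of Lemma \ref{linear}, a contradiction.

\emph{Step 3. The case $a_j\ge a>0$ along a subsequence.} By \eqref{Vj}, $\int_Q\omega(U_j)\le C$. Let $\nu_y$ be a Young measure of $U_j$ on $\HH^*$. Then $\la\nu_y,\omega\ra<\infty$ a.e. By \eqref{growth} and truncation in $r$,
\begin{gather*}
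F^\psi(U_j)\rightharpoonup\la\nu_y,F^\psi\ra\quad\text{in }L^{1/\vartheta'},\\
(F^{\psi_1}\wedge F^{\psi_2})(U_j)\rightharpoonup\la\nu_y,F^{\psi_1}\wedge F^{\psi_2}\ra\quad\text{in }L^1.
\end{gather*}
Since $1/\vartheta'>4/3$, the mean-zero stream functions of $F^{\psi_i}(U_j)-E_j^{\psi_i}$ converge weakly in $W^{1,4/3}$ and strongly in $L^4$. By \eqref{Ej}, the distributional Jacobian of their limits is therefore the integrable function $\la\nu_y,F^{\psi_1}\wedge F^{\psi_2}\ra$.

M\"uller's theorem \cite{Muller} states that, if the distributional Jacobian of a planar $W^{1,4/3}$ map is integrable, then it equals the pointwise Jacobian a.e. This gives \eqref{tartar} for a.e. $y$. By Lemma \ref{reduction}, $U_j$ converges in measure in the compact metrizable space $\HH^*$. Since $h_j\to0$, it follows that $a_j\to0$, again a contradiction.
\end{proof}

\section{Regularity Estimate for $\gamma\in(1,5/3)$}

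We first construct a kernel that is positive for nearby states. Let $b(U)=b_0(U)(1,u,r)$, where $b_0\in C_c^\infty(\HH)$ equals $1$ near $(0,1)$. Let $b_1\in C_c^\infty(\HH;[0,1])$ equal $1$ near $\supp b$. Let $B\subset\HH$ be a compact rectangle containing a neighborhood of $\supp b_1$.

Choose $R\ge1$ and $\psi_0\in C_c^\infty(-R,R)$ with $\psi_0=1$ on $[z,w]$ for all $U\in B$. For $\xi\ge1$, let $\tilde F_\xi$ be the pair generated by $(i\xi)^{-1}(\psi_0e^{i\xi k})'$. It agrees with $F_\xi$ on $B$. Define
\[
K(U,U')=\int_1^\infty\xi^{2\lambda+2-n}\,[\re\tilde F_\xi]\wedge[\im\tilde F_\xi]\,d\xi,\qquad W=(1+r)^{2\lambda}\mathbf 1_{\Sigma_R}.
\]

\begin{lemma}\label{kernel}
We have $|\tilde F_\xi|\le C\xi^{-\lambda-1}W$ on $\HH^*$. For $U,U'\in B$,
\begin{equation}\label{lip}
|[\tilde F_\xi]|\le C\xi^{-\lambda-1}\min\{1,\xi|U-U'|\}.
\end{equation}
There are $c,\delta_0>0$ such that $K(U,U')\ge c|U-U'|^n$ if $U,U'\in B$ and $|U-U'|\le2\delta_0$.
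\end{lemma}

\begin{proof}
Let $U\in\Sigma_R$. If $r\le2R$, then $|F_\xi|\le C(1+|\xi|)^{-\lambda-1}$ by \eqref{decay}. Multiplying the generator by $\psi_0$ or $\psi_0'$ amounts to a convolution in $\xi$ with a Schwartz function, which preserves this bound.

If $r>2R$, assume by symmetry that $u\le0$. Then $|w|\le r$, and $r/2\le k-z\le3r$ for $|k|\le R$. An integration by parts gives
\[
\tilde F_\xi=\xi^{-1}\int e^{i\xi k}(w-k)_+^{\lambda-1}\phi(k)\,dk,
\]
where $\phi\in C_c^\infty(-R,R)$ and all its derivatives are $O(r^{\lambda+1})$. The integral is $O(r^{\lambda+1}(1+|w|)^{\lambda-1}\xi^{-\lambda})$. This proves the first bound. The bound \eqref{lip} follows from \eqref{bessel}.

For the last assertion, consider pairs $U,U'\in B$ converging to a common state $U_0$. Put $l=|U-U'|$, and assume that $[w]/l\to v_1$ and $[z]/l\to v_2$, so that $(v_1,v_2)\ne0$. By \eqref{Q}, and since $\theta(2\lambda+2)=1+\theta$,
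\begin{align*}
K=O(l^2)&+\frac{1+\theta-n\theta}{2}\int_1^\infty\xi^{2\lambda+1-n}|[\eta_\xi]|^2\,d\xi\\
&-(1-\theta)[u]\int_1^\infty\xi^{2\lambda+2-n}\im\big(\overline{\eta_\xi}\,[\eta_\xi]\big)\,d\xi.
\end{align*}
The asymptotics of $J$ give, uniformly on $B$,
\[
\xi^{\lambda+1}\eta_\xi=c_1r^\lambda\big(e^{i(\xi w-\phi_0)}+e^{i(\xi z+\phi_0)}\big)+O(1/\xi),
\]
with constants $c_1>0$ and $\phi_0$. Replace $\xi$ by $\xi/l$. By \eqref{lip}, the rescaled integrands are dominated by $C\xi^{-n}\min\{1,\xi\}$, which is integrable because $1<n<2$. The products of a $w$-term and a $z$-term contain the factor $e^{\pm2ir\xi/l}$, so they disappear by the Riemann-Lebesgue lemma. Let
\[
c_2=\int_0^\infty\xi^{-n}\sin\xi\,d\xi=n\int_0^\infty\xi^{-n-1}(1-\cos\xi)\,d\xi>0.
\]
We obtain
\begin{align*}
\frac{K}{c_1^2c_2r_0^{2\lambda}\,l^n}&\to\sum_{i=1,2}\Big(\Big(\frac{1+\theta}{n}-\theta\Big)|v_i|^n-(1-\theta)\frac{v_1+v_2}{2}|v_i|^{n-1}\operatorname{sgn}v_i\Big)\\
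&\ge\Big(\frac{1+\theta}{n}-1\Big)\big(|v_1|^n+|v_2|^n\big)>0,
\end{align*}
by Chebyshev's sum inequality and $n<1+\theta$. The assertion follows by compactness.
\end{proof}

Decrease $\delta_0$ so that $b_1=1$ within distance $2\delta_0$ of $\supp b$, and $B$ contains all states within distance $\delta_0$ of $\supp b_1$. For $U:\R^2\to\HH^*$, set
\begin{gather*}
\cN^2=\int(\mathbf 1_{\{\rho>0\}}+\rho^2)\,dy,\qquad \cD_\omega(M)=\sup_{h\in MQ}\int d_\omega\big(U,U(\cdot+h)\big)\,dy,\\
\cE_M=\sup\big\{\|\dv F^\psi(U)\|_{H^{-1}(\R^2)}:\ \psi\in C_c^2(-M,M),\ \|\psi\|_{C^2}\le1\big\}.
\end{gather*}
By \eqref{growth}, $\cE_M\le CM\cN$. The next proposition is one step of the induction on scales.

\begin{proposition}\label{step}
There is $c_3=c_3(\gamma)\in(0,1)$ with the following property. For each $\kappa>0$, there are $M,C\ge1$ such that every $U$ with $\cN<\infty$ satisfies
\[
\sup_{h\in Q}\int|D_hb(U)|^n\,dy\le\kappa\,\cD_\omega(M)+C\cN^{2-c_3}\cE_M^{c_3}.
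\]
\end{proposition}

\begin{proof}
\emph{Step 1. Localization.} Let $N\ge1$. Let $\Gamma$ be the convolution of $b_1(U)$ with a standard mollifier of radius $N$, and put
\begin{gather*}
\cJ=\sup_{h\in2NQ}\int_{\{U\in B,\ |D_hU|>\delta_0\}}\big(1+W(U(y+h))^2\big)\,dy,\\
\cG_h=\{y:\ U(y),U(y+h)\in B,\ |D_hU(y)|\le2\delta_0\}.
\end{gather*}
In Steps 1 and 2, the constants do not depend on $N$. For $h,h'\in Q$ we claim that
\begin{align}
\int|D_hb(U)|^n\,dy&\le C\int_{\cG_h}\Gamma|D_hU|^n\,dy+C\cJ,\label{loc1}\\
\int_{\R^2\setminus\cG_h}(\Gamma+|\nabla\Gamma|)\big(1+W(U(y+h'))^2\big)\,dy&\le C\cJ.\label{loc2}
\end{align}

For \eqref{loc1}, consider the points where $D_hb(U)\ne0$. Those with $|D_hU|>\delta_0$ have measure at most $2\cJ$. The others lie in $\cG_h$, and $U(y)$ is within $\delta_0$ of $\supp b$ there. At such a point, $1-\Gamma(y)$ is at most an average over $h''\in NQ$ of $\mathbf 1_{\{|D_{h''}U(y)|>\delta_0\}}$. So the integral of $1-\Gamma$ over these points is at most $\cJ$.

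For \eqref{loc2}, bound $\Gamma+|\nabla\Gamma|$ by $C$ times the average over $h''\in NQ$ of $\mathbf 1_{\supp b_1}(U(y+h''))$. Suppose that $V=U(y+h'')\in\supp b_1$. If $|U(y+h')-V|>\delta_0$, the integrand is counted in $\cJ$. If not, the integrand is bounded, and one of $U(y),U(y+h)$ is at distance greater than $\delta_0$ from $V$, because $y\notin\cG_h$. This event is also counted in $\cJ$.

\emph{Step 2. Small increments.} Write $\dv\tilde F_\xi(U)=\dv E+f$ with $\|E\|_2+\|f\|_2\le C\xi^2\cE_R$. Apply Lemma \ref{inter} to the real and imaginary parts of $\tilde F_\xi(U)-E$, and test with $\Gamma$. All terms containing $E$ or $f$ are estimated by the Cauchy-Schwarz inequality, so
\[
\int\Gamma\,D_h\re\tilde F_\xi\wedge D_h\im\tilde F_\xi\,dy\le C\int|\nabla\Gamma|\,\la|\tilde F_\xi|\ra_h\,|D_h\tilde F_\xi|\,dy+C\xi^4\cN\cE_R.
\]
Multiply by $\xi^{2\lambda+2-n}$ and integrate over $1\le\xi\le\Xi$. By Lemma \ref{kernel}, the frequencies $\xi>\Xi$ contribute at most $C\Xi^{1-n}\cN^2$ to $\int\Gamma K\,dy$. Off $\cG_h$, we use the first bound of that lemma and \eqref{loc2}. On $\cG_h$, we use \eqref{lip} and the lower bound on $K$. There the factor $W(U(y+\zeta h))$ arising from $\la|\tilde F_\xi|\ra_h$ is bounded unless $y\notin\cG_{\zeta h}$, in which case \eqref{loc2} applies again. Altogether,
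\[
c\int_{\cG_h}\Gamma|D_hU|^n\,dy\le C\int_{\cG_h}|\nabla\Gamma||D_hU|^{n-1}dy+C\cJ+C\Xi^{1-n}\cN^2+C\Xi^{2\lambda+7}\cN\cE_R.
\]

Next, $|\nabla\Gamma|\le CN^{-3}\int_{NQ}|D_{h'}b_1(U)|\,dh'$. Both $|D_{h'}b_1(U)|^n$ and $\mathbf 1_{\cG_h}|D_hU|^n$ are bounded by $C$ times $d_\omega$ of the corresponding pair of states. By Young's inequality, the first term on the right is at most $CN^{-1}\cD_\omega(N)$. Optimizing over $\Xi\ge1$ and using \eqref{loc1}, we get
\begin{equation}\label{small}
\int|D_hb(U)|^n\,dy\le CN^{-1}\cD_\omega(N)+C\cJ+C\cN^{2-c_3}\cE_R^{c_3}.
\end{equation}
Fix $N$ so that $CN^{-1}\le\kappa/2$.

\emph{Step 3. Large increments.} By \eqref{growth}, the part of $\cJ$ where $U(y+h)\in\Sigma_R\cap\{r>R_1\}$ is at most $CR_1^{-1/4}\cD_\omega(2N)$ for large $R_1$. The rest is at most $C(R_1)$ times
\[
\cJ_0=\sup_{h\in2NQ}|\{U\in B,\ |D_hU|>\delta_0\}|.
\]
Apply Proposition \ref{large}, with a parameter $\kappa'$, to the maps $y\mapsto U(y_0+M_1y)$, where $M_1=3N/\ell_0$. If $\dv F^\psi(U)=\dv E+f$, then for these maps $e^\psi\le C\|(E,f)\|_{L^2(y_0+M_1Q)}$, as one sees by integrating $f$ in $x$. Integration over $y_0\in\R^2$ gives
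\[
\cJ_0\le16\kappa'\,\cD_\omega(2M_1)+C\cN\cE_M,
\]
provided that $(-M,M)$ contains the supports of the members of $\cF_0$. Choose $R_1$ large, then $\kappa'$ small, and then $M\ge\max\{2M_1,R\}$ large. The proposition follows from \eqref{small}.
\end{proof}

We now apply this estimate around every state, by means of the Galilean and scaling symmetries of \eqref{Euler}.

\begin{proposition}\label{reg2}
Let $1<\gamma<5/3$. There is $s=s(\gamma)>0$ such that every $\delta$-approximate solution satisfies $\cS(U;\ell)\le C\ell^s$ for $\delta\le\ell\le1$, with $C=C(\gamma,C_0,T,L)$.
\end{proposition}

\begin{proof}
Extend $U$ by the vacuum outside $\Omega$. Below, $c$ and $C'$ denote positive exponents that depend only on $\gamma$.

\emph{Step 1. Entropy dissipation at scale $\ell$.} Let $\psi\in C_c^2(-R',R')$, $R'\ge1$, with $\|\psi\|_{C^2}\le1$, and let $F=F^\psi(U)$. Then $\|F\|_{\gamma+1}\le CR'$. Put $\mathsf T=\ell(1-\ell^2\Delta)^{-1/2}$. The operator $\mathsf T\dv$ is bounded on $L^{3/2}$ and on $L^{\gamma+1}$, uniformly in $\ell$. The kernel of $\mathsf T$ has $L^{3/2}$-norm $C\ell^{1/3}$.

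Let $\varphi\in C_c^\infty(\Omega)$ be a cutoff equal to $1$ at distance greater than $\ell^{1/6}$ from $\partial\Omega$. Then $\|(1-\varphi)F\|_{3/2}\le CR'\ell^{1/36}$. Also, $\dv(\varphi F)-(\varphi g^\psi)_x$ is a measure of mass at most $CR'\ell^{-1/6}$. For $\delta\le\ell\le1$, it follows that $\|\mathsf T\dv F\|_{3/2}\le CR'\ell^{1/36}$. Interpolation with $L^{\gamma+1}$ gives $\|\mathsf T\dv F\|_2\le CR'\ell^c$, that is,
\begin{equation}\label{err}
\|\dv(F(\ell\,\cdot))\|_{H^{-1}}\le CR'\ell^{c-1}.
\end{equation}

\emph{Step 2. Rescaling.} Regard $I=(k,\tau)\in\HH$ as the map $(u,r)\mapsto(k+\tau u,\tau r)$. This makes $\HH$ a group, with left Haar measure $dI=\tau^{-2}dkd\tau$. Write $\la I\ra=1+|k|+\tau+\tau^{-1}$ and
\[
P_I=\{|t|<1/\tau,\ |x-kt|<1\},\qquad \cD(I,\ell)=\sup_{h\in\ell P_I}\int|D_hb(I^{-1}U)|^n\,dy.
\]
The map $\hat U(t,x)=I^{-1}U(\ell t/\tau,\ell x+k\ell t/\tau)$ satisfies
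\[
\dv F^\psi(\hat U)=\ell\tau^{-2\lambda-2}\big(\dv F^{\psi((\cdot-k)/\tau)}(U)\big)(\ell t/\tau,\ell x+k\ell t/\tau).
\]
By \eqref{err}, it has $\cN\le C\la I\ra^{C'}\ell^{-1}$ and $\cE_M\le C_M\la I\ra^{C'}\ell^{c-1}$. The change of variables has Jacobian $\ell^2/\tau$ and maps $P_{I'}$ onto $\ell P_{II'}$. Note also that $Q\subset(1+|I'|)P_{I'}$.

If $I^{-1}V$ is close to $(0,1)$, then $|b(I^{-1}V)-b(I^{-1}V')|$ is at least a fixed multiple of $\varrho(V,V')$. These $I$ form a set of fixed Haar measure. Hence, for $(f,j)=(\omega,n)$ and for $(f,j)=(\rho,1)$,
\begin{equation}\label{cover}
\big(f(V)+f(V')\big)\varrho(V,V')^j\le C_2\int_\HH f(I)\,|b(I^{-1}V)-b(I^{-1}V')|^j\,dI,
\end{equation}
with $C_2=C_2(\gamma)$. Applying Proposition \ref{step} to $\hat U$, we obtain, for $\delta\le\ell\le1$,
\begin{equation}\label{rec}
\cD(I,\ell)\le C_2\kappa\int_\HH\omega(I')\,\cD\big(II',M(1+|I'|)\ell\big)\,dI'+C\la I\ra^{C'}\ell^c.
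\end{equation}

\emph{Step 3. Closing the estimate.} Let $a=4\lambda+\frac12$. Where $b(I^{-1}U)\ne0$, the value $r$ is comparable to $\tau$ and $|u-k|\le C\tau$. So Definition \ref{approx} gives, for every $\ell>0$,
\begin{equation}\label{apriori}
\tau^a\cD(I,\ell)\le C\tau^a\min\big\{\tau^{-4\lambda-4},\ \tau^{-2\lambda-1}(1+k^2)^{-1}\big\}\le C\la I\ra^{-c}.
\end{equation}
The weight $\omega$ was chosen so that
\[
C_3:=\int_\HH\omega(I)\tau^{-a}(1+|I|)^{1/8}\,dI=\iint\tau^{-3/4}(1+|I|)^{-11/8}\,dkd\tau<\infty.
\]
Take $\kappa=1/(4C_2C_3)$; this fixes $M$. Take $s_1>0$ so small that $\tau^a$ times the last term of \eqref{rec} is bounded by $C$ times a positive power of $\ell$ when $\la I\ra\le\ell^{-s_1}$. For small $s_2\in(0,\frac18]$ with $M^{s_2}\le2$, and for any positive $\ell_*\ge\delta$, let
\[
X=\sup\{\tau^a\ell^{-s_2}\cD(I,\ell):\ I\in\HH,\ \ell\ge\ell_*\}.
\]
This is finite by \eqref{apriori}. If $\ell\ge1$ or $\la I\ra\ge\ell^{-s_1}$, then \eqref{apriori} bounds the expression in the supremum by $C$, provided that $s_2=s_2(\gamma)$ is small enough. Otherwise, \eqref{rec} bounds it by $C_2C_3\kappa M^{s_2}X+C\le\frac12X+C$. Therefore $X\le C$, independently of $\ell_*$.

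Finally, the shift $(0,\ell)$ belongs to $2\ell P_I$ for every $I$. Use \eqref{cover} with $(f,j)=(\rho,1)$, and split the integral at $\la I\ra=R'$. By H\"older's inequality, the part $\la I\ra\le R'$ contributes at most $C(R')^{C'}\ell^{s_2/n}$ to $\cS(U;\ell)$. The other part contributes at most
\[
C\int_{\{\la U\ra\ge R'/C\}}\rho\,dy\le C(R')^{-c},
\]
by the energy bound. Choosing $R'$ to be a small negative power of $\ell$ completes the proof.
\end{proof}

\section{Vanishing Viscosity Limit with General Viscosity Coefficients}

The estimates of Section 3 and Propositions \ref{reg1} and \ref{reg2} lead to our main theorem.

\begin{theorem}\label{main}
Let $\gamma>1$, and let $\mu^\e$ satisfy \eqref{visc}; for instance, $\mu^\e=\e\rho^\alpha$ with any $\alpha\in\R$. Let $(\rho^\e,u^\e)$ be smooth solutions of \eqref{NS} whose initial data satisfy, with $E_0,E_1$ independent of $\e$:
\begin{enumerate}
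\item[(i)] $E[\rho_0^\e,u_0^\e]\le E_0$;
\item[(ii)] $\int_\R\mu^\e(\rho_0^\e)^2|\rho_{0,x}^\e|^2(\rho_0^\e)^{-3}\,dx\le E_1$;
\item[(iii)] $(\rho_0^\e,\rho_0^\e u_0^\e)\to(\rho_0,m_0)$ in distributions as $\e\to0$.
\end{enumerate}
Then there are $s=s(\gamma)>0$, given by \eqref{s} when $\gamma\ge5/3$, and $\beta,\kappa_0>0$, depending only on $\gamma$ and $\Lambda$, such that the following hold.
\begin{enumerate}
\item[(a)] For all $T,L>0$, there is $C$ independent of $\e$ such that
\begin{gather*}
\|(\rho^\e,m^\e)\|_{W^{\beta,1}((0,T)\times(-L,L))}\le C,\\
\cS(U^\e;\ell)\le C\ell^s\qquad\text{for }\e^{\kappa_0}\le\ell\le1.
\end{gather*}
\item[(b)] Along a subsequence, $(\rho^\e,m^\e)$ converges almost everywhere, and in $W^{\beta,1}((0,T)\times(-L,L))$ for all $T,L$, to a finite-energy entropy solution $(\rho,m)$ of \eqref{Euler} with data $(\rho_0,m_0)$. This solution satisfies $\cS(U;\ell)\le C\ell^s$ for $0<\ell\le1$, and $\rho|u|^3+\rho^{\gamma+\theta}\in L^1_{loc}(\R^2_+)$.
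\end{enumerate}
\end{theorem}

\begin{proof}
All norms below are taken over bounded rectangles $(0,T)\times(-L,L)$, where $T$ and $L$ may be enlarged from line to line.

\emph{Step 1. Uniform regularity.} The bound on $\cS(U^\e;\ell)$ follows from Lemmas \ref{energy}--\ref{higher} and Propositions \ref{reg1} and \ref{reg2}. Let $V=(\rho^\e,m^\e)$. Write a shift by $\ell$ as the difference of shifts by $\ell+\e^{\kappa_0}$ and by $\e^{\kappa_0}$. Then \eqref{dist} and the energy bound give
\[
\|D_{(0,\ell)}V\|_1\le C(\ell+\e^{\kappa_0})^{s/2}.
\]
For $\e\le\ell\le1$, the right side is at most $C\ell^{\kappa_0s/2}$.

For $\ell<\e$, let $V_R$ be $V$ multiplied by a cutoff in the state variables that equals $1$ on $\{1/R\le\rho\le R,\ |u|\le R\}$ and is supported in the corresponding set for $2R$. The energy bound gives $\|V-V_R\|_1\le CR^{-c}$. Since $\mu^\e\ge\e(2R)^{-\Lambda}$ on the support of the cutoff, Lemma \ref{energy} gives $\|\partial_xV_R\|_2\le CR^{C'}\e^{-1/2}$. Here $c$ and $C'$ depend only on $\gamma$ and $\Lambda$. Thus
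\[
\|D_{(0,\ell)}V\|_1\le C\big(R^{-c}+R^{C'}\ell^{1/2}\big).
\]
Optimizing in $R$, we find $\beta_1=\beta_1(\gamma,\Lambda)>0$ such that $\|D_{(0,\ell)}V\|_1\le C\ell^{\beta_1}$ for all $\ell\le1$.

The fluxes in \eqref{NS} are locally bounded in $L^1$. Mollifying in $x$ at scale $\ell$ therefore gives $\|D_{(\tau,0)}V\|_1\le C(\ell^{\beta_1}+\tau/\ell)$. Take $\ell=\tau^{1/(1+\beta_1)}$. It follows that $V$ is bounded in $W^{\beta,1}$ for every $\beta<\beta_1/(1+\beta_1)$, and hence also precompact in each of these spaces. This proves (a) and provides a subsequence that converges as stated in (b).

\emph{Step 2. The limit solves \eqref{Euler}.} By Lemma \ref{higher}, for $1\le R\le\e^{-\kappa_0}$, the integrals of $\rho^\e|u^\e|^2$ over $\{|u^\e|>R\}$ and of $\rho^\e(r^\e)^2$ over $\{r^\e>R\}$ are at most $C/R$. So the energy densities are equi-integrable. They tend to zero in $L^1$ on $\{\rho=0\}$, while $U^\e\to U$ a.e. on $\{\rho>0\}$.

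For Lipschitz $\psi$ we have $|F^\psi|\le C\rho(1+u^2+r^2)$. Therefore
\begin{equation}\label{conv}
F^\psi(U^\e)\to F^\psi(U)\qquad\text{in }L^1_{loc}(\R^2_+).
\end{equation}
Since $S^\e\to0$ in $L^2$, we may pass to the limit in the weak formulation of \eqref{NS}, including the initial data. Fatou's lemma gives $E[\rho,u](t)\le(1+E_0)e^{C_1t}$, the bound on $\cS(U;\ell)$, and, by Lemma \ref{higher}, the local integrability of $\rho|u|^3+\rho^{\gamma+\theta}$.

\emph{Step 3. The energy inequality.} The energy flux is not covered by \eqref{conv}. We therefore truncate the generating function, as is also done in \cite{CKV}. Let $\psi_j(0)=\psi_j'(0)=0$ and
\[
\psi_j''(k)=\min\big\{1,\ (2-j^{-1}\ln|k|)_+\big\}.
\]
Each $\psi_j$ is convex and Lipschitz. Since $\varpi\in L^2$, we have, uniformly in $(u,r)\in\HH$,
\[
\Big|\int\zeta\,\psi_j''(u+r\zeta)\,\varpi\,d\zeta\Big|\le\frac1j\int_0^1\Big|\ln\frac{|u/r+\zeta|}{|u/r-\zeta|}\Big|\,\varpi\,d\zeta\le\frac Cj.
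\]
By \eqref{mpsi}, $\mathfrak m^{\psi_j}\le Cj^{-1}\mu^\e|u^\e_xr^\e_x|$. Lemmas \ref{energy}--\ref{diss} and \eqref{conv} now give, for $0\le\varphi\in C_c^\infty((0,T)\times\R)$,
\[
-\int F^{\psi_j}(U)\cdot\nabla\varphi\,dy\le\frac Cj\|\varphi\|_\infty.
\]
As $j\to\infty$, $F^{\psi_j}(U)\to F^{k^2/2}(U)$ pointwise, with the locally integrable majorant $C\rho(1+|u|^3+r^3)$. Hence $\dv F^{k^2}(U)\le0$, and all the conditions of Definition \ref{def} hold.
\end{proof}

\begin{remark}\label{exist}
For $\mu^\e=\e$, conditions (i)--(iii) are conditions (ii)--(iv) of \cite[Theorem 8.1]{CP}. For regular data with density bounded above and below, global solutions without vacuum are provided by Hoff \cite{Hoff} for constant viscosity. They are provided by Mellet-Vasseur \cite{MV} for $0\le\alpha<1/2$ and for viscosities bounded between positive constants.

We make no claim of global smooth solvability for strongly degenerate viscosities. However, for any $\mu^\e$ satisfying \eqref{visc}, the viscosities
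\[
\mu^{\e,j}(\rho)=\mu^\e\Big(\frac{\rho+1/j}{1+\rho/j}\Big)
\]
are bounded between positive constants, satisfy \eqref{visc} with the same $\e$ and $\Lambda$, and converge to $\mu^\e$ as $j\to\infty$. Our estimates are uniform in $j$. By lower semicontinuity and a diagonal argument, the conclusions of Theorem \ref{main} therefore also hold when each $(\rho^\e,m^\e)$ is only an $L^1_{loc}$ limit, as $j\to\infty$, of smooth solutions with viscosities $\mu^{\e,j}$ and the same initial data.
\end{remark}

\end{document}
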